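\documentclass[10pt]{article}

\usepackage{amsmath,amssymb}

\title{An Exact Formula for the Speed of the One-dimensional Excited Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\no}{\noindent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\maketitle

\begin{abstract}
We compute the speed of the excited random walk on $\Z$ with $M$ cookies per site, for every $M$ and for deterministic or i.i.d.\ cookies of either sign. The answer is a ratio of two determinants whose entries are explicit integrals of gamma functions. For three equal cookies, the first case in which the speed can be positive, it reduces to a closed expression in the gamma and digamma functions. It follows that the speed is analytic in the cookie strengths throughout the ballistic phase, and that it is not an algebraic function of them. The same determinants give the probability of no return and the constants in all the non-diffusive limit theorems of the transient regime.
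\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Place a stack of $M$ cookies on each integer. A walker who finds cookies at his current site eats the top one and takes a nearest-neighbor step with the bias which that cookie prescribes. At an empty site he takes a symmetric step. This is the excited random walk (ERW), introduced by Benjamini and Wilson \cite{bw} for one cookie and by Zerner \cite{zerner} for several; see \cite{survey} for a survey.

Its phases are determined by the mean total drift $\delta$ of a stack. Zerner proved that the walk is transient to the right exactly when $\delta>1$, and asked whether finitely many cookies can produce a positive speed. Mountford, Pimentel and Valle \cite{mpv} raised the question of what the speed is for more than two cookies. For equal cookies they showed that it is positive when $M$ is large and zero when $1<\delta<2$, and they conjectured that it is positive whenever $\delta>2$. Basdevant and Singh \cite{bs1} proved the conjecture, and Kosygina and Zerner \cite{kz} extended both criteria to random cookies of either sign. The limit laws of the transient walk were found in \cite{bs2,kz,km}, in each case up to an undetermined constant.

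The value of the speed has remained unknown. Basdevant and Singh, who describe its calculation as a challenging problem, expressed it through the stationary law of an infinite Markov chain. They deduced that it is continuous and has a positive right derivative at $\delta=2$. Madden, Kidd, Levin, Peterson, Smith and Stangl \cite{madden} reduced the problem to $M-2$ unknown stationary probabilities and obtained upper and lower bounds for $M=3$. An exact speed is known for a different walk, in which the cookie at a site survives until the first step to the left \cite{pinsky,carper}. Our purpose is to solve the problem for the original model, with any number of cookies.

\medskip

We now describe the model formally. An environment is an array $\omega(x,r)\in[0,1]$, $x\in\Z$, $r\ge1$. Given $\omega$, the walk $(X_n)$ starts at $0$, and on its $r$-th visit to $x$ it jumps to $x+1$ with probability $\omega(x,r)$ and to $x-1$ otherwise. As in \cite{kz,km}, we assume that the stacks $\omega(x,\cdot)$ are i.i.d., that $\omega(x,r)=1/2$ for $r>M$, and that
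\begin{equation}\label{eq:ell}
\EE\prod_{r=1}^M\omega(0,r)>0,\qquad \EE\prod_{r=1}^M(1-\omega(0,r))>0 .
\end{equation}
Here $\PP$ and $\EE$ average over both the environment and the walk. The main example is the deterministic stack $\omega(x,r)=p_r\in(0,1)$, $r\le M$. By symmetry it is enough to study transience to the right, so throughout the paper
$$
\delta=\sum_{r=1}^M\EE[2\omega(0,r)-1]>1 .
$$
The speed is the almost sure limit $v=\lim X_n/n$.

To state the formula, toss a sequence of coins which, given $\omega$, are independent with success probabilities $\omega(0,1),\omega(0,2),\dots$. Let $F_k$ be the number of failures before the $(k+1)$-th success and let $f_k(s)=\EE[s^{F_k}]$. This is an explicit rational function, see (\ref{eq:Bk}). Define numbers $a_r\in\C$ and $e_2,\ell_k,m_k\in\R$ by
\begin{align}
R(\lambda)&=\EE\prod_{r=1}^M\big(1+(2\omega(0,r)-1)\lambda\big)=\prod_{r=1}^M(1+a_r\lambda)=1+\delta\lambda+e_2\lambda^2+\cdots, \label{eq:R}\\
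B_k(\lambda)&=(1+\lambda)^{-k-1}R(\lambda)-f_k(1-\lambda)=\ell_k\lambda+m_k\lambda^2+\cdots. \label{eq:B}
\end{align}
For a deterministic stack $a_r=2p_r-1$. Put
$$
s(t)=1-\frac1t,\qquad w(t)=\frac1t\prod_{r=1}^M\frac{\Gamma(t+a_r)}{\Gamma(t)},\qquad Q_j(t)=\frac{\pi^2\cot^{j-1}(\pi t)}{\sin^2(\pi t)},
$$
and, for $j\ge1$ and $k\ge0$,
\begin{equation}\label{eq:A}
A_{jk}=\frac1{2\pi i}\int_{\cC}\big(f_k(s(t))-s(t)^k\big)\,w(t)\,Q_j(t)\,dt .
\end{equation}
If $\re a_r>-1/2$ for all $r$, as in the setting of \cite{mpv,bs1}, then $\cC$ is the line $\re t=1/2$, oriented upwards. In general a bounded part of this line is bent to the right, so that every $-a_r$ lies to its left while $1$ stays to its right (see Section \ref{sec:main}). The integrals converge exponentially fast. Finally, for $u=(u_0,\dots,u_{M-1})$ let
$$
\Delta(u)=\det\begin{pmatrix}
u_0&\cdots&u_{M-1}\\
A_{1,0}&\cdots&A_{1,M-1}\\
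\vdots&&\vdots\\
A_{M-1,0}&\cdots&A_{M-1,M-1}
\end{pmatrix},
\qquad
\langle u\rangle=(\delta-1)\frac{\Delta(u)}{\Delta(\ell)} .
$$
We write $\mathbf 1_0,\dots,\mathbf 1_{M-1}$ for the coordinate vectors. Our main result is the following.

\begin{theorem}\label{thm1}
The determinant $\Delta(\ell)$ is not zero, and:
\begin{enumerate}
\item[(i)] If $\delta>2$, the speed is
\begin{equation}\label{eq:speed}
v=\frac{\delta-2}{2e_2-\delta-2\langle m\rangle}.
\end{equation}
\item[(ii)] For $0\le k<M$, the probability that the walk jumps exactly $k$ times from $0$ to $-1$ is $\langle\mathbf 1_k\rangle$. The probability that it never returns to $0$ is $\EE[\omega(0,1)]\,\langle\mathbf 1_0\rangle$.
\item[(iii)] As functions of the law of the first $M$ tosses, the probabilities in (ii) are analytic wherever $\delta>1$, and the right side of (\ref{eq:speed}) is analytic wherever $\delta\ge2$. In particular, for deterministic stacks the speed is a real-analytic function of $(p_1,\dots,p_M)$ in the ballistic phase, and this function continues analytically across $\delta=2$.
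\end{enumerate}
\end{theorem}

For $M=2$ the probability of no return was found by Zerner \cite{zerner}. A positive speed requires $M\ge3$, and for three equal cookies the integrals can be evaluated.

\begin{theorem}\label{thm2}
Suppose that each site has three cookies of strength $p\in(2/3,1)$. Let $q=1-p$, $a=2p-1$,
$$
\alpha=\frac{\sin(\frac{\pi a}2)\,\Gamma(\frac a2)^3}{2\pi\,\Gamma(\frac{3a}2)},\qquad
\beta=\frac{\cos(\frac{\pi a}2)\,\Gamma(\frac{a+1}2)^3}{2\pi\,\Gamma(\frac{3a+1}2)},\qquad
H=\frac{\Gamma'(a)}{\Gamma(a)}-\Gamma'(1),
$$
and
$$
\Phi=\frac{a^2-p^2(1+\beta-a\alpha/2)}{p^2(3p-2)\alpha-3aq-3pq^2H}.
$$
The probability of no return is $(3a-1)\Phi/a$. For $p>5/6$ the speed is
\begin{equation}\label{eq:speed3}
v=\frac{3a-2}{3a(2a-1)-(3a-1)^2\,\Phi},
\end{equation}
and it is not an algebraic function of $p$ on any subinterval of $(5/6,1)$.
\end{theorem}

For $p=0.9$ this gives $v\approx0.7287$, where the bounds of \cite{madden} give $0.7225<v<0.7303$.

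When the speed is zero, the corresponding question is to find the constant in the sublinear growth of $X_n$. One more determinant answers it, and also fixes the size of the stable fluctuations in the ballistic phase. Let
\begin{equation}\label{eq:J}
w^*(t)=\frac1t\prod_{r=1}^M\frac{\Gamma(1-t)}{\Gamma(1-t-a_r)},\qquad
\eta_k=\Res_{t=0}\,w^*(t)f_k(s(t)),\qquad J=\langle\eta\rangle .
\end{equation}

\begin{theorem}\label{thm3}
Let $1<\delta\le4$ and $\nu=\delta/2$. Then $J>0$. For $\delta\ne2,4$ let $Y$ be the stable variable with
$$
\EE[e^{-\theta Y}]=\exp\Big(-\frac{2^\nu\,\Gamma(\nu+\frac12)\,\Gamma(1-\nu)}{\sqrt\pi}\,J\,\theta^\nu\Big),\qquad\theta\ge0 .
$$
The following limits hold in distribution:
\begin{enumerate}
\item[(i)] If $1<\delta<2$, then $X_n/n^\nu\to Y^{-\nu}$.
\item[(ii)] If $\delta=2$, then $X_n\log n/n\to1/J$.
\item[(iii)] If $2<\delta<4$, then $(X_n-vn)/n^{1/\nu}\to-v^{1+1/\nu}\,Y$.
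\item[(iv)] If $\delta=4$, then $(X_n-vn)/\sqrt{n\log n}$ converges to the centered normal law with variance $3Jv^3$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:crit}
The scalings and the types of the limits in Theorem \ref{thm3} are those of \cite{bs2,km}. What is new is the value of the constants. At $\delta=2$ the denominator in (\ref{eq:speed}) equals $2J$, so the constant in (ii) is twice the critical slope of $v$ as a function of $\delta$. For three cookies of strength $5/6$ it is $1/J\approx8.41$. For $\delta>4$ the walk is diffusive \cite{kz}, and we obtain the variance only as a series, see Remark \ref{rem:clt}.
\end{remark}

We work with the branching process of left jumps, which goes back to \cite{kks} and was brought to this model in \cite{bs1}. The substitution $s=1-1/t$ appears in \cite{bs1} for integer $t$, where it serves to extract asymptotics. We let $t$ be complex. Away from finitely many states, one step of the chain then acts on $k\mapsto w(t)s(t)^k$ as the shift $t\mapsto t+1$. Integrating against periodic functions of $t$, a classical device for difference equations \cite{norlund}, produces bounded functions which are exactly harmonic outside a finite set. Each of them gives a linear relation between the first $M$ stationary probabilities, and we prove that these relations are independent. They supply the equations that were missing in \cite{bs1,madden}.

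%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Technical Estimates}\label{sec:tech}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $T_n$ be the hitting time of $n\ge0$ and let $U^n_x$ be the number of jumps from $x$ to $x-1$ before $T_n$. Let $(Z_n)$ be the Markov chain on $\{0,1,2,\dots\}$ with $Z_0=0$ and transition operator $\cP u(k)=\EE[u(F_k)]$. By (\ref{eq:ell}) it is irreducible and aperiodic. We use the following facts from \cite[Section 2]{bs1}; for random stacks see \cite{kz} and \cite[Section 2]{km}. The vector $(U^n_n,\dots,U^n_0)$ has the law of $(Z_0,\dots,Z_n)$, and
\begin{equation}\label{eq:T}
T_n=n+2\sum_{x=0}^nU^n_x+2\sum_{x<0}U^n_x ,
\end{equation}
where the last sum is almost surely bounded in $n$ by transience. The chain is positive recurrent, and its stationary law $\mu=(\mu_k)$ is the law of the total number of jumps from $0$ to $-1$. Moreover
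\begin{equation}\label{eq:vmu}
v=\frac1{1+2\mu(x)} .
\end{equation}
Here $\mu(u)=\sum_k\mu_ku(k)$, and $x^\gamma$ stands for the function $k\mapsto k^\gamma$. Since the chain is recurrent, every solution of $\cP u=u$ which is bounded, or real and bounded below, is constant. The letter $C$ denotes finite constants which may change from line to line.

\begin{lemma}\label{lem:B}
Each $B_k$ is a polynomial with $B_k(0)=0$, and $B_k=0$ for $k\ge M-1$. No $a_r$ belongs to $(-\infty,-1]$. For every $k\ge0$,
\begin{equation}\label{eq:mom}
(\cP-I)x\,(k)=1-\delta+\ell_k,\qquad(\cP-I)x^2\,(k)=(4-2\delta)k+d_k,
\end{equation}
where $d_k=3(1-\delta)+2e_2+\ell_k-2m_k$.
\end{lemma}

\no\textbf{Proof:} Let $L$ be the number of failures in the first $M$ tosses. Conditioning on $\omega$ gives $R(\lambda)=\EE[(1-\lambda)^L(1+\lambda)^{M-L}]$. Thus $R\ge\PP(L=0)>0$ on $[0,1]$, which proves the claim about the $a_r$.

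If $M-L\le k$, then $k+1-(M-L)$ successes remain to be obtained with fair coins. Each is preceded by a geometric number of failures, whose generating function at $1-\lambda$ is $(1+\lambda)^{-1}$. This event therefore contributes equally to the two terms of (\ref{eq:B}), and
\begin{equation}\label{eq:Bk}
B_k(\lambda)=\EE\big[(1-\lambda)^L(1+\lambda)^{M-L-k-1}-(1-\lambda)^{F_k};\ M-L>k\big].
\end{equation}
This is a finite sum over outcomes of the first $M$ tosses, and each term is a polynomial vanishing at $0$. The event is empty for $k\ge M$, and for $k=M-1$ it forces $L=F_k=0$. Comparing the coefficients of $\lambda$ and $\lambda^2$ in (\ref{eq:B}) gives
$$
\EE F_k=k+1-\delta+\ell_k,\qquad \EE[F_k(F_k-1)]=(k+1)(k+2-2\delta)+2e_2-2m_k,
$$
and (\ref{eq:mom}) follows. $\square$

\bigskip

For $\gamma>0$ and a function $u$ on $\{0\}\cup[1,\infty)$ which is $C^4$ on $[1,\infty)$, put
$$
\|u\|_\gamma=|u(0)|+\max_{0\le j\le4}\ \sup_{y\ge1}\ y^{j-\gamma}|u^{(j)}(y)| .
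$$
Let $\cL u(k)=ku''(k)+(1-\delta)u'(k)$ for $k\ge1$, and $\cL u(0)=0$.

\begin{lemma}\label{lem:taylor}
\begin{enumerate}
\item[(a)] For every $\gamma>0$ and $k\ge0$, $\ |(\cP-I-\cL)u(k)|\le C_\gamma\|u\|_\gamma(1+k)^{\gamma-2}$.
\item[(b)] $\mu(x^\gamma)<\infty$ for $0<\gamma<\delta-1$.
\item[(c)] $\mu((\cP-I)x^\gamma)=0$ for $0<\gamma<\delta$.
\end{enumerate}
\end{lemma}

\no\textbf{Proof:} (a) Each $F_k$ has all moments, so we may suppose that $k\ge M$; note that $M\ge2$. By Lemma \ref{lem:B}, $F_k$ is distributed as the sum of $F_{M-1}$ and of $k-M+1$ geometric variables of mean $1$ and variance $2$, all independent. Hence $D=F_k-k$ satisfies
$$
\EE D=1-\delta,\quad \EE D^2=2k+O(1),\quad \EE D^3=O(k),\quad \EE D^{r}=O(k^{r/2})\ \text{ for even } r .
$$
Expand $u(k+D)$ around $k$ to third order. If $|D|\le k/2$, the remainder is at most $C\|u\|_\gamma k^\gamma(D/k)^4$. If $|D|>k/2$, we bound $u(k+D)$ and each Taylor term separately and get $C\|u\|_\gamma k^\gamma(D/k)^r$, for a fixed even $r\ge\max(\gamma,4)$. Taking expectations proves (a).

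(b) Since $\cL x^{\gamma+1}=(\gamma+1)(\gamma+1-\delta)x^\gamma$, part (a) gives $(\cP-I)x^{\gamma+1}\le C-cx^\gamma$ for some $c>0$. Therefore
$$
0\le\EE Z_n^{\gamma+1}\le Cn-c\sum_{j<n}\EE Z_j^\gamma .
$$
As $Z_j$ converges in law to $\mu$, Fatou's lemma gives $\mu(x^\gamma)\le C/c$.

(c) Let $u_N(y)=y^\gamma\chi(y/N)$, where $\chi$ is smooth, compactly supported and equal to $1$ on $[0,1]$. By stationarity $\mu((\cP-I)u_N)=0$. The norms $\|u_N\|_\gamma$ are bounded, so (a) gives $|(\cP-I)u_N(k)|\le C(1+k)^{\gamma-1}$. This bound is $\mu$-integrable by (b), and we may let $N\to\infty$. $\square$

\bigskip

Applying (c) to (\ref{eq:mom}), we obtain two identities which are, in different notation, those of \cite{bs1,madden}:
\begin{equation}\label{eq:two}
\mu(\ell)=\delta-1,\qquad\text{and}\qquad\mu(d)=2(\delta-2)\mu(x)\ \text{ if }\delta>2 .
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
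\section{Proof of Theorem \ref{thm1}}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first fix the contour. Take $\cC=\{\xi(y)+iy:y\in\R\}$, where $\xi\ge1/2$ is a smooth function, equal to $1/2$ for large $|y|$, such that
\begin{equation}\label{eq:contour}
\xi(0)<1\qquad\text{and}\qquad\xi(-\im a_r)>-\re a_r\quad\text{for every }r .
\end{equation}
Such a function exists because no $a_r$ lies in $(-\infty,-1]$. On $\cC$ and to its right, $w$ is holomorphic and has no zeros, and $|s(t)|\le1$. In the strip between $\cC$ and $\cC+1$, as $|\im t|\to\infty$, Stirling's formula gives $|w(t)|\le C|t|^{\delta-1}$, while $|Q_j(t)|\le Ce^{-2\pi|\im t|}$. The function $Q_j$ has period $1$. Its only pole in the strip is at $t=1$, and has order exactly $j+1$.

The weight $w$ was chosen so that
\begin{equation}\label{eq:rec}
w(t+1)=\frac t{t+1}\,R(1/t)\,w(t).
\end{equation}
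Since $(1+1/t)^{-1}=s(t+1)$, taking $\lambda=1/t$ in (\ref{eq:B}) gives the basic identity
\begin{equation}\label{eq:shift}
w(t)f_k(s(t))=w(t+1)s(t+1)^k-w(t)B_k(1/t).
\end{equation}
For $j\ge1$ define a bounded function of $k\ge0$ by
$$
h_j(k)=\frac1{2\pi i}\int_\cC s(t)^k\,w(t)\,Q_j(t)\,dt .
$$

\begin{lemma}\label{lem:harm}
For all $j\ge1$ and $k\ge0$,
\begin{equation}\label{eq:res}
(\cP-I)h_j(k)=A_{jk}=\Res_{t=1}\,s(t)^kw(t)Q_j(t)-\frac1{2\pi i}\int_\cC B_k(1/t)w(t)Q_j(t)\,dt .
\end{equation}
In particular, $A_{jk}=0$ if $k\ge M-1$ and $k>j$, and $A_{jj}\ne0$ if $j\ge M-1$.
\end{lemma}

\no\textbf{Proof:} The first equality is Fubini's theorem, as $|s|\le1$ on $\cC$. For the second, insert (\ref{eq:shift}) in (\ref{eq:A}). By the periodicity of $Q_j$, the terms which do not involve $B_k$ add up to
$$
\frac1{2\pi i}\Big(\int_{\cC+1}-\int_\cC\Big)s(t)^kw(t)Q_j(t)\,dt ,
$$
and this is the residue at $1$. If $k\ge M-1$ then $B_k=0$. Since $s^kw$ has a zero of order exactly $k$ at $1$, the residue vanishes for $k>j$ and does not vanish for $k=j$. $\square$

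\bigskip

The main step is to show that these functions give all the relations we need.

\begin{proposition}\label{prop:basis}
The $M-1$ vectors $(A_{j0},\dots,A_{j,M-1})$, $1\le j\le M-1$, form a basis of the hyperplane $\{u\in\C^M:\sum_{k<M}\mu_ku_k=0\}$.
\end{proposition}

\no\textbf{Proof:} Since $h_j$ is bounded, stationarity gives
\begin{equation}\label{eq:orth}
\sum_{k\ge0}\mu_kA_{jk}=\mu((\cP-I)h_j)=0 .
\end{equation}
For $j\le M-1$ the terms with $k\ge M$ vanish by Lemma \ref{lem:harm}, so the vectors lie in the hyperplane. It remains to prove that they are independent.

Suppose that $\sum_{j<M}b_jA_{jk}=0$ for every $k<M$, and put $h=\sum b_jh_j$ and $Q=\sum b_jQ_j$. Then $\cP h=h$ at every state, so $h$ is constant. As $1-s(t)=1/t$, the equality $h(k)=h(k+1)$ reads
$$
\int_\cC s(t)^k\,w(t)Q(t)\,\frac{dt}t=0,\qquad k\ge0 .
$$
For $|\zeta|<1$ and $t\in\cC$ we have
\begin{equation}\label{eq:geom}
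\frac1t\sum_{k\ge0}\zeta^ks(t)^k=\frac1{(1-\zeta)(t-z)},\qquad z=\frac\zeta{\zeta-1},
\end{equation}
and $z$ ranges over the half-plane $\re z<1/2$. Hence $\int_\cC w(t)Q(t)(t-z)^{-1}dt=0$ on this half-plane.

Let $G$ be the principal part of $wQ$ at $1$. The residue of $w(t)Q(t)/(t-z)$ at $t=1$ is $-G(z)$. Moving the contour to $\cC+1$ therefore gives
$$
G(z)=-\frac1{2\pi i}\int_{\cC+1}\frac{w(t)Q(t)}{t-z}\,dt,\qquad\re z<1/2 .
$$
The right side is holomorphic in the connected region to the left of $\cC+1$, which contains $z=1$. So $G$ has no pole at $1$, that is, $G=0$. Since $w(1)\ne0$, the function $Q$ has no pole at $1$. The poles of the $Q_j$ have distinct orders, so every $b_j$ is zero. $\square$

\bigskip

\no\textbf{Proof of (i) and (ii):} By Proposition \ref{prop:basis}, $\Delta$ is a non-zero linear form which vanishes on the hyperplane. Thus $\Delta(u)$ is a fixed non-zero multiple of $\sum_{k<M}\mu_ku_k$. The sequence $\ell$ vanishes for $k\ge M-1$, and $\mu(\ell)=\delta-1\ne0$ by (\ref{eq:two}). It follows that $\Delta(\ell)\ne0$ and
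\begin{equation}\label{eq:bracket}
\langle u\rangle=\sum_{k<M}\mu_ku_k\qquad\text{for every }u\in\C^M .
\end{equation}
This proves the first claim of (ii). Almost surely, the walk avoids returning to $0$ exactly when it steps to $1$ and then never jumps from $1$ to $0$. This has probability $\EE[\omega(0,1)]\mu_0$, which is the second claim. Finally,
\begin{equation}\label{eq:mud}
\delta-2+\mu(d)=2e_2-\delta-2\langle m\rangle
\end{equation}
by the definition of $d$. For $\delta>2$ the left side equals $(\delta-2)(1+2\mu(x))$ by (\ref{eq:two}), and (i) follows from (\ref{eq:vmu}). $\square$

\bigskip

\no\textbf{Proof of (iii):} Let $\mathbf p$ be the vector of probabilities of the $2^M$ outcomes of the first $M$ tosses. For deterministic stacks it is a polynomial in $(p_1,\dots,p_M)$. By the proof of Lemma \ref{lem:B}, the functions $R$, $B_k$ and $f_k$ are linear in $\mathbf p$.

Let $\mathbf p$ vary in a small complex neighborhood of a given vector, with the sum of its coordinates kept equal to $1$. The numbers $-a_r$ are the roots of the monic polynomial $t^MR(1/t)$. They vary continuously, so a single contour satisfies (\ref{eq:contour}) throughout the neighborhood. For $t\in\cC$, $w(t)$ is a symmetric holomorphic function of these roots, and hence a holomorphic function of $\mathbf p$. It is bounded by a fixed power of $1+|t|$, up to a constant, uniformly in the neighborhood. So the $A_{jk}$ are holomorphic in $\mathbf p$. Since $\Delta(\ell)\ne0$, the same is true of $\langle\mathbf 1_k\rangle$ and $\langle m\rangle$.

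It remains to check that (\ref{eq:mud}) does not vanish when $\delta\ge2$. We have seen this for $\delta>2$. Suppose that $\delta=2$ and $\mu(d)=0$. By (\ref{eq:mom}) there is a real $b$ such that $(\cP-I)(x^2+bx)$ vanishes for $k\ge M$, and this function has $\mu$-mean zero. By Proposition \ref{prop:basis} it equals $(\cP-I)h$ for a linear combination $h$ of $h_1,\dots,h_{M-1}$. Then $x^2+bx-\re h$ is harmonic, bounded below and not constant, which contradicts recurrence. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm2}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Now $M=3$, $R(\lambda)=(1+a\lambda)^3$, $\delta=3a$, $e_2=3a^2$, and $\cC$ is the line $\re t=1/2$. Splitting (\ref{eq:Bk}) according to the time of the $(k+1)$-th success, we find
$$
B_0(\lambda)=p\big((1+a\lambda)^2-1\big)+pq(1-\lambda)a\lambda,\qquad B_1(\lambda)=p^2a\lambda,\qquad B_2=0 .
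$$
Thus $\ell=(pa(2+q),\,p^2a,\,0)$ and $m=(pa(a-q),\,0,\,0)$, where $a-q=3p-2=(3a-1)/2$. By Lemma \ref{lem:harm}, $A_{12}=0$. Expanding the determinants along their last column, we get
\begin{equation}\label{eq:mu0}
\mu_0=\frac{3a-1}{pa}\cdot\frac{A_{11}}{(2+q)A_{11}-pA_{10}},
\end{equation}
and the denominator is not zero because $\Delta(\ell)\ne0$. We have to show that the second fraction is $\Phi$.

Write $w(t)=t^2V(t)$ with $V(t)=\Gamma(t+a)^3/\Gamma(t+1)^3$. Near an integer $n$ we have $Q_1(t)=(t-n)^{-2}+O(1)$, so (\ref{eq:res}) becomes
\begin{equation}\label{eq:A1k}
A_{1k}=(s^kw)'(1)-\ell_kI_1-m_kI_0,\qquad I_r=\frac1{2\pi i}\int_\cC t^rV(t)Q_1(t)\,dt .
\end{equation}

\begin{lemma}\label{lem:wilson}
$I_0=\Gamma(a)^3(\alpha+3H)$ and $I_1=\Gamma(a)^3(1+\beta-a\alpha/2)$.
\end{lemma}

\no\textbf{Proof:} Move the contour to $\re t=-a/2$. The only pole crossed is $t=0$. It contributes $V'(0)=3H\Gamma(a)^3$ to $I_0$ and $V(0)=\Gamma(a)^3$ to $I_1$. On the new line put $t=-a/2+iy$. The reflection formula gives
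\begin{align*}
V(t)Q_1(t)&=-\frac{\sin\pi t}\pi\,\Gamma(t+a)^3\Gamma(-t)^3\\
&=\frac1\pi\,\big|\Gamma(\tfrac a2+iy)\big|^6\Big(\sin\frac{\pi a}2\cosh\pi y-i\cos\frac{\pi a}2\sinh\pi y\Big).
\end{align*}
We use the de Branges--Wilson integral (\cite{wilson}, \cite[\S5.13]{nist}): for $z_1,\dots,z_4>0$,
$$
\frac1{4\pi}\int_\R\left|\frac{\prod_{r=1}^4\Gamma(z_r+iy)}{\Gamma(2iy)}\right|^2dy=\frac{\prod_{r<r'}\Gamma(z_r+z_{r'})}{\Gamma(z_1+z_2+z_3+z_4)} .
$$
By dominated convergence it also holds for $z_4=0$. Take $z_1=z_2=z_3=a/2$, and $z_4=0$ or $z_4=1/2$. In these two cases $|\Gamma(z_4+iy)/\Gamma(2iy)|^2$ equals $4\cosh\pi y$ and $4y\sinh\pi y$ respectively. Hence
\begin{align*}
\int_\R|\Gamma(\tfrac a2+iy)|^6\cosh\pi y\,dy&=\pi\,\Gamma(a)^3\,\frac{\Gamma(\frac a2)^3}{\Gamma(\frac{3a}2)},\\
\int_\R|\Gamma(\tfrac a2+iy)|^6\,y\sinh\pi y\,dy&=\pi\,\Gamma(a)^3\,\frac{\Gamma(\frac{a+1}2)^3}{\Gamma(\frac{3a+1}2)} .
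\end{align*}
Terms which are odd in $y$ integrate to zero. So along the new line the integral of $VQ_1/(2\pi i)$ is $\Gamma(a)^3\alpha$, and that of $(t+a/2)VQ_1/(2\pi i)$ is $\Gamma(a)^3\beta$. Adding the residues proves the lemma. $\square$

\bigskip

We have $(sw)'(1)=w(1)=a^3\Gamma(a)^3$ and $w'(1)=w(1)(3H+3/a-1)$. By (\ref{eq:A1k}) and Lemma \ref{lem:wilson},
\begin{align*}
\frac{A_{11}}{a\Gamma(a)^3}&=a^2-p^2(1+\beta-a\alpha/2),\\
\frac{A_{10}}{a\Gamma(a)^3}&=3a-a^2+3a^2H-p(2+q)(1+\beta-a\alpha/2)-p(a-q)(\alpha+3H).
\end{align*}
The identities $(2+q)a^2-p(3a-a^2)=-3aq$ and $a^2-p(a-q)=q^2$ then give
$$
\frac{(2+q)A_{11}-pA_{10}}{a\Gamma(a)^3}=p^2(3p-2)\alpha-3aq-3pq^2H .
$$
By (\ref{eq:mu0}), the probability of no return is $p\mu_0=(3a-1)\Phi/a$. Also $2\langle m\rangle=2m_0\mu_0=(3a-1)^2\Phi$, so (\ref{eq:speed}) becomes (\ref{eq:speed3}).

Finally, $\Phi$ extends to a meromorphic function of $a\in\C$. If $v$ were algebraic on an interval, then $\Phi$ would satisfy a polynomial equation over $\C(a)$ on that interval, and hence on all of $\C$. An algebraic function which is meromorphic on $\C$ is rational. But as $a\to+\infty$, Stirling's formula shows that $\alpha$ and $\beta$ decay exponentially and that $H\sim\log a$. Thus $\Phi\sim-2/(a\log a)$, which is impossible for a rational function. $\square$

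%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm3}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Preliminaries}

Since $\cL x^\delta=0$, the function $(\cP-I)x^\delta$ is $\mu$-integrable by Lemma \ref{lem:taylor}(a) and (b). Part (c) of that lemma does not cover this critical exponent. We compute the mean by means of one more explicit function, which is again harmonic outside a finite set but is now unbounded.

\begin{lemma}\label{lem:flux}
$\mu((\cP-I)x^\delta)=\Gamma(1+\delta)\,J$.
\end{lemma}

\no\textbf{Proof:} The function $w^*$ of (\ref{eq:J}) satisfies the recursion (\ref{eq:rec}), and hence (\ref{eq:shift}) holds with $w^*$ in place of $w$. Its only possible singularities are a simple pole at $0$ and poles of order at most $M$ at the positive integers. Define
$$
h^*(k)=\Res_{t=0}\,s(t)^kw^*(t)=\frac1{2\pi i}\oint s(t)^kw^*(t)\,dt,
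$$
where the integral is over the circle $|t+1/3|=1$. On this circle $|s(t)|<2$. By (\ref{eq:B}), the only possible pole of $f_k$ is at $s=2$, which corresponds to $t=-1$. We may therefore integrate the power series of $f_k$ term by term, and
$$
\cP h^*(k)=\frac1{2\pi i}\oint f_k(s(t))w^*(t)\,dt=\eta_k+\Res_{t=-1}f_k(s(t))w^*(t).
$$
By (\ref{eq:shift}) the last residue is $h^*(k)$. The same identity shows that $\eta_k=0$ for $k\ge M$, since $w^*(t+1)s(t+1)^k$ is then regular at $0$. So (\ref{eq:bracket}) gives
\begin{equation}\label{eq:hstar}
\mu((\cP-I)h^*)=J .
\end{equation}

Next we find the growth of $h^*$. For small $\zeta$, (\ref{eq:geom}) holds on the circle, and Cauchy's formula gives
$$
\sum_{k\ge0}h^*(k)\zeta^k=\tau\prod_{r=1}^M\frac{\Gamma(\tau)}{\Gamma(\tau-a_r)},\qquad\tau=\frac1{1-\zeta}.
$$
The right side is holomorphic for $\zeta\notin[1,\infty)$. By Stirling's formula it equals $\tau^{1+\delta}+c\,\tau^\delta+O(|\tau|^{\delta-1})$ as $\zeta\to1$ with $|\arg(1-\zeta)|\le3\pi/4$, for some constant $c$. By the transfer theorem of \cite{fo}, a function holomorphic off $[1,\infty)$ which is $O(|\tau|^{\delta-1})$ in this sector has Taylor coefficients $O(k^{\delta-2})$. Hence
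$$
h^*(k)=\frac{k^\delta}{\Gamma(1+\delta)}+c'k^{\delta-1}+O\big((1+k)^{\delta-2}\big).
$$
The second term does not contribute to (\ref{eq:hstar}), by Lemma \ref{lem:taylor}(c). Neither does the third, because it is $\mu$-integrable. $\square$

\bigskip

For $\delta=2$ the lemma says that $\mu(d)=2J$. With (\ref{eq:mud}), this proves the claim made in Remark \ref{rem:crit}.

\subsection{The tail of a cycle}

Let $\sigma=\inf\{n\ge1:Z_n=0\}$, $S_n=Z_0+\dots+Z_{n-1}$ and $S=S_\sigma$. Recall that $\mu(u)=\mu_0\EE\sum_{n<\sigma}u(Z_n)$ for $u\ge0$. Kosygina and Mountford \cite[Theorems 2.1 and 2.2]{km} proved that there are constants $c_1,c_2\in(0,\infty)$ such that
\begin{equation}\label{eq:km}
\PP(\sigma>y)\sim c_1y^{-\delta},\qquad\PP(S>y)\sim c_2y^{-\nu}\qquad\text{as }y\to\infty .
\end{equation}
We identify $c_2$, using a test function suggested by their approximation of $Z$ by a squared Bessel process.

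\begin{proposition}\label{prop:tail}
For $1<\delta\le4$ we have $\mu_0c_2=\Gamma(\nu+\frac12)J/\sqrt\pi$. In particular $J>0$.
\end{proposition}

\no\textbf{Proof:} Let $\Psi(y)=2^{1-\nu}y^\nu K_\nu(y)/\Gamma(\nu)$, where $K_\nu$ is the modified Bessel function. We use the following standard facts \cite[Chapter 10]{nist}. The function $\Psi$ is positive, $\Psi(0)=1$, and $y\Psi''+(1-\delta)\Psi'=y\Psi$. It decays exponentially at infinity, as do its derivatives. For $\delta\ne2,4$,
$$
\Psi(y)=\Big(1-\frac{y^2}{2(\delta-2)}+\cdots\Big)+y^\delta\Big(\frac{\Gamma(-\nu)}{2^\delta\Gamma(\nu)}+\cdots\Big),
$$
while for $\delta=2$ and $\delta=4$ respectively,
\begin{align*}
\Psi(y)&=(1+\cdots)+y^2\log y\,\big(\tfrac12+\cdots\big),\\
\Psi(y)&=\big(1-\tfrac14y^2+\cdots\big)-y^4\log y\,\big(\tfrac1{16}+\cdots\big).
\end{align*}
Each parenthesis is a convergent power series in $y^2$.

Put $\kappa=0$ if $\delta\le2$ and $\kappa=1/(2(\delta-2))$ if $\delta>2$. For $0<\theta<1/2$ let
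$$
\Psi_\theta(y)=\Psi(y\sqrt\theta),\qquad u_\theta(y)=\Psi_\theta(y)-1+\kappa\theta y^2 .
$$
Let $\rho_\theta=\theta^\nu$ if $\delta\ne2,4$ and $\rho_\theta=\theta^\nu\log(1/\theta)$ otherwise. For $j\le4$, the $j$-th derivative of $\Psi(y)-1+\kappa y^2$ is bounded on $(0,\infty)$ by $Cy^{\delta-j}$, with an extra factor $1+\log^+(1/y)$ when $\delta=2,4$. Together with the expansions, this gives
\begin{equation}\label{eq:utheta}
\|u_\theta\|_\delta\le C\rho_\theta,\qquad\lim_{\theta\to0}\frac{u_\theta(k)}{\rho_\theta}=b\,k^\delta,
\end{equation}
where $b=2^{-\delta}\Gamma(-\nu)/\Gamma(\nu)$ for $\delta\ne2,4$, $b=-1/4$ for $\delta=2$, and $b=1/32$ for $\delta=4$.

Define
$$
\mu^\theta_k=\mu_0\,\EE\sum_{n<\sigma}e^{-\theta S_{n+1}}1_{\{Z_n=k\}} .
$$
Then $\mu_k^\theta\le e^{-\theta k}\mu_k$, and $\mu^\theta_k\to\mu_k$ as $\theta\to0$. Sum the increments of the bounded process $e^{-\theta S_n}\Psi_\theta(Z_n)$ up to the integrable time $\sigma$. By the Markov property,
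$$
\mu_0(\EE e^{-\theta S}-1)=\sum_k\mu_k^\theta\big(\cP\Psi_\theta(k)-e^{\theta k}\Psi_\theta(k)\big).
$$
We have $\cL\Psi_\theta(k)=\theta k\Psi_\theta(k)$ by the differential equation, and $(\cP-I-\cL)x^2=d$ by (\ref{eq:mom}). So the right side equals
\begin{equation}\label{eq:three}
\sum_k\mu^\theta_k\,(\cP-I-\cL)u_\theta(k)-\sum_k\mu^\theta_k\,(e^{\theta k}-1-\theta k)\Psi_\theta(k)-\kappa\theta\sum_k\mu_k^\theta d_k .
\end{equation}
We treat the three sums in turn.

For fixed $k$, $\cL u_\theta(k)$ equals $\theta k\Psi_\theta(k)=O(\theta)$ if $\delta\le2$, and $\theta k(\Psi_\theta(k)-1)=O(\theta^2)$ if $\delta>2$. In both cases it is $o(\rho_\theta)$. By (\ref{eq:utheta}), the function $\rho_\theta^{-1}(\cP-I-\cL)u_\theta$ therefore converges pointwise to $b(\cP-I)x^\delta$. By Lemma \ref{lem:taylor} it is dominated by the $\mu$-integrable function $C(1+k)^{\delta-2}$. Lemma \ref{lem:flux} now shows that the first sum is $(b\,\Gamma(1+\delta)J+o(1))\rho_\theta$.

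For the other two sums choose $\gamma\in(0,2]$ with $\delta-2<\gamma<\delta-1$ if $\delta<4$, and $\gamma=2$ if $\delta=4$. Then $\theta^{1+\gamma/2}=o(\rho_\theta)$. Since $y^2\Psi(y)\le Cy^\gamma$, the second sum, which is non-negative, is at most
$$
\sum_k\mu_k(\theta k)^2\Psi_\theta(k)\le C\theta^{1+\gamma/2}\mu(x^\gamma)=o(\rho_\theta).
$$

The third sum is present only for $\delta>2$. In that case $\kappa\mu(d)=\mu(x)=\mu_0\EE S$ by (\ref{eq:two}). The sequence $d$ is bounded, and
$$
0\le\sum_k(\mu_k-\mu_k^\theta)\le\mu_0\EE[\sigma(1-e^{-\theta S})]\le\theta^{\gamma/2}\,\EE[\sigma S^{\gamma/2}].
$$
The last expectation is finite by (\ref{eq:km}) and H\"older's inequality, because $1/\delta+\gamma/\delta<1$. So the last term of (\ref{eq:three}) is $-\theta\mu_0\EE S+o(\rho_\theta)$.

Let $\Lambda(\theta)=\EE e^{-\theta S}-1$ if $\delta\le2$, and $\Lambda(\theta)=\EE e^{-\theta S}-1+\theta\EE S$ if $\delta>2$. We have shown that
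$$
\mu_0\Lambda(\theta)/\rho_\theta\to b\,\Gamma(1+\delta)J .
$$
On the other hand, (\ref{eq:km}) and an integration by parts show that $\Lambda(\theta)/\rho_\theta$ tends to $-c_2\Gamma(1-\nu)$ if $\delta\ne2,4$, to $-c_2$ if $\delta=2$, and to $c_2$ if $\delta=4$. In all three cases
$$
\mu_0c_2=\frac{\Gamma(1+\delta)}{2^\delta\,\Gamma(1+\nu)}\,J=\frac{\Gamma(\nu+\frac12)}{\sqrt\pi}\,J,
$$
by the duplication formula. $\square$

\subsection{The limit laws}

The remaining step is the renewal argument of \cite{kks,bs2,km}, which we repeat to keep track of the constants. The successive cycles of $Z$ from $0$ give i.i.d.\ copies $(\sigma^{(j)},S^{(j)})$ of $(\sigma,S)$. The number $N_n$ of cycles completed by time $n$ satisfies $N_n/n\to\mu_0$ almost surely. By positive recurrence, the contribution of the unfinished cycle is tight. By (\ref{eq:T}), up to tight errors, $T_n$ is thus distributed as
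$$
\sum_{j\le N_n}\big(\sigma^{(j)}+2S^{(j)}\big).
$$
Likewise, for $\delta>2$, $T_n-n/v$ is distributed as
$$
\sum_{j\le N_n}\big((1-1/v)\sigma^{(j)}+2S^{(j)}\big),
$$
and these summands are centered by (\ref{eq:vmu}). By (\ref{eq:km}) and Proposition \ref{prop:tail}, in both sums the summands have left tail $O(y^{-\delta})$ and right tail asymptotic to $\mu_0^{-1}c_*y^{-\nu}$, where
$$
c_*=2^\nu\,\Gamma(\nu+\tfrac12)\,J/\sqrt\pi .
$$
Note that $c_*=J$ for $\delta=2$ and $c_*=3J$ for $\delta=4$.

We apply the classical limit theorems for i.i.d.\ sums. Their functional form allows us to replace $N_n$ by $\mu_0n$, and we obtain
\begin{align*}
\frac{T_n}{n^{1/\nu}}&\to Y\quad(1<\delta<2), & \frac{T_n}{n\log n}&\to J\quad(\delta=2),\\
\frac{T_n-n/v}{n^{1/\nu}}&\to Y\quad(2<\delta<4), & \frac{T_n-n/v}{\sqrt{n\log n}}&\to\mathcal N(0,3J)\quad(\delta=4).
\end{align*}
To pass from $T_n$ to $X_n$, let $E_{y,r}$ be the event that the walk jumps to the left at least once from each of the sites $y+1,\dots,y+r$. For integers $y,r\ge1$,
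$$
\{T_y>n\}\subset\{X_n<y\}\subset\{T_{y+r}>n\}\cup E_{y,r}.
$$
The probability of $E_{y,r}$ is the probability that the stationary chain avoids $0$ for $r$ consecutive steps. It does not depend on $y$ and tends to $0$ as $r\to\infty$. In the four cases, take for $y$ the integer part of $zn^\nu$, $zn/\log n$, $vn+zn^{1/\nu}$ and $vn+z\sqrt{n\log n}$ respectively. Letting $n\to\infty$ and then $r\to\infty$ gives (i)--(iv). $\square$

\begin{remark}\label{rem:clt}
The whole law $\mu$ is determined by the integrals (\ref{eq:A}): by (\ref{eq:orth}) and Lemma \ref{lem:harm}, $\mu_j=-A_{jj}^{-1}\sum_{k<j}\mu_kA_{jk}$ for $j\ge M-1$. This gives the variance when $\delta>4$. By (\ref{eq:mom}), Lemma \ref{lem:taylor}(c) and Proposition \ref{prop:basis}, the equation $(I-\cP)g=x-\mu(x)$ has a solution
$$
g=\frac{x^2}{2(\delta-2)}+b_0x+\re\sum_{j=1}^{M-1}b_jh_j,
$$
whose coefficients solve a finite linear system. The sum $\sum_{j<n}(Z_j-\mu(x))$ differs by a tight term from the martingale with increments $g(Z_{j+1})-\cP g(Z_j)$. Since $\mathrm{Var}\,g(F_k)=O(1+k^3)$ is $\mu$-integrable, the martingale central limit theorem and the inversion above show that the limit law of $(X_n-vn)/\sqrt n$ has variance $4v^3\sum_k\mu_k\,\mathrm{Var}\,g(F_k)$.
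\end{remark}

\end{document}
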